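# All real zeros of a random fewnomial system in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the real sparse analogue of Smale's 17th problem posed by Rojas and Ye. All real zeros of $n$ Gaussian polynomials in $n$ variables, with arbitrary supports of size at most $t$ and exponents at most $d$, can be found in expected time $t^{O(n)}(\log d)^{O(1)}$. The exponent $O(n)$ is optimal. On every input, the running time depends only polylogarithmically on a condition number. For fixed $n$, we also compute the homology of random fewnomial varieties in expected polynomial time. Finally, we show that Kushnirenko's bound $\prod(t_i-1)$ on the number of positive zeros holds on average, up to a factor $C^n$.

## 1. Introduction

### 1.1 The problem and earlier work

Consider $n$ polynomials in $n$ variables with $m$ monomials in total, exponents at most $d$, and independent standard Gaussian coefficients. Rojas and Ye [RY] asked whether all real zeros can be approximated with $O((m\log d)^\nu)$ operations on average, where $\nu$ depends only on $n$.

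Tonelli-Cueto and Tsigaridas [TT] describe this goal as out of reach. They prove a first case, using the solver of Jindal and Sagraloff [JS]: one variable, zeros in $[-1,1]$, and a support containing $0$ and $1$. In one variable there is also Sagraloff's bound on arithmetic complexity [Sa].

To my knowledge, the best results in several variables are the following.

* **Binomial systems** can be solved in average polynomial time (Paouris, Phillipson and Rojas [PPR]).
* **Generic systems with at most $n+2$ distinct monomials** admit real zero counting in polynomial time for fixed $n$ (Rojas [Ro]).
* **Systems near a tropical limit** can be solved by a real homotopy (Ergür and de Wolff [EW]).
* **For general supports**, the bounds for real solving and for topology are polynomial in $d$ rather than $\log d$ [BPR, CKMW, BCL, TT].

The best general bound on the expected number of positive zeros of a Gaussian system with $t_i$ terms in the $i$th equation is $4^{-n}\prod t_i(t_i-1)$. It is due to Ergür, Telek and Tonelli-Cueto [ETT], following [BET, Bü].

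### 1.2 Results

Let $q\le n$ and $t,d\ge2$. The input is a system
$$f_i(x)=\sum_{a\in A_i}2^{w_{ia}}\xi_{ia}\,x^a\qquad(i=1,\dots,q),$$
where $A_i\subset\{0,\dots,d\}^n$ has $t_i\le t$ elements. The scales $w_{ia}$ are integers with $|w_{ia}|\le d$, and one may take them all to be zero. The system is *square* if $q=n$.

Exponents and scales are given in binary. The digits of the real numbers $\xi_{ia}$ are read on demand. Cost means the number of bit operations. A real-number machine can extract digits, so our upper bounds also hold in the arithmetic model of [RY]. Throughout, $\log=\log_2$, and $C$ denotes absolute constants.

To *solve* a square system is to output exactly one floating-point vector $x^{(0)}$ for each zero $x^*\in(\mathbb R^*)^n$. Its Newton iterates must satisfy Smale's inequality in every coordinate:
$$|x^{(k)}_j-x^*_j|\le 2^{1-2^k}|x^{(0)}_j-x^*_j|.$$
Zeros with vanishing coordinates are treated in Remark 5.1.

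For $\rho\ge1$, a system is *$\rho$-random* if the $\xi_{ia}$ are independent, have densities at most $\rho$, and satisfy $\mathbb E|\xi_{ia}|\le1$. Supports and scales are arbitrary. Standard Gaussian systems are $1$-random. After rescaling, the model also contains smoothed inputs and the "zintzo" polynomials of [TT].

**Theorem 1 (the Rojas–Ye problem).** There is a deterministic algorithm, correct whenever it halts, that solves $\rho$-random square systems at expected cost at most
$$(C\rho t^3)^n\,\bigl(t\log(\rho d)\bigr)^C .$$

The condition number $\kappa$ in the next theorem is defined in Section 2.

**Theorem 2 (every input, and all moments).** The same algorithm solves every square system with $\kappa<\infty$ at cost at most
$$t^{n+C}\bigl(n\log(td\kappa)\bigr)^{Cn}.$$
For $\rho$-random systems and every $k\ge1$,
$$\bigl(\mathbb E\,\mathrm{cost}^k\bigr)^{1/k}\le t^{n+C}\bigl(kn\log(\rho td)\bigr)^{Cn}.$$

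The logarithmic dependence on $\rho$ has a worst-case consequence. Write any system with $\frac12\le|\xi_{ia}|<1$, enlarging $d$ if necessary. Replace all digits after the first $b+1$ by random bits. The result is $2^{b+1}$-random. Thus *every* square system can be solved with coefficientwise relative backward error $2^{-b}$ in expected time $t^{n+C}(n(b+\log td))^{Cn}$.

**Theorem 3 (optimality).** Consider square systems with standard Gaussian coefficients.

(a) For all $n,t$ there are supports with $d=O(t^2\log nt)$ and at least $\frac14(t-1)^{n-1}$ real zeros in expectation.

(b) Suppose the existence of a zero in $(\mathbb R^*)^n$ can be decided in expected time $(n\log d)^{O(1)}$ for all supports with $t=3$. Then $\mathrm{NP}\subseteq\mathrm{BPP}$.

(c) Suppose it can be decided for all supports in expected time $O_n((t\log d)^{\nu(n)})$ with $\nu(n)=o(n)$. Then the randomized Exponential Time Hypothesis fails.

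Part (b) gives a conditional negative answer, in the bit model, to a question of [PPR].

**Theorem 4 (topology).** Fix $n$ and let $q\le n$. The integral homology groups of $\{f=0\}\subset(\mathbb R^*)^n$ can be computed in time polynomial in $t$, $\log d$ and $\log\kappa$. For $\rho$-random systems, the expected time is polynomial in $t$ and $\log(\rho d)$.

**Theorem 5 (Kushnirenko's bound on average).** A square system with independent centered Gaussian coefficients of arbitrary positive variances has at most $C^n\prod_i(t_i-1)$ positive zeros in expectation.

Theorem 5 is sharp up to the value of $C$. Take $f_i=\sum_{j<t_i}\xi_{ij}\epsilon^{j^2}x_i^j$. As $\epsilon\to0$, each sign change in $f_i$ yields a positive zero, so the expectation tends to $2^{-n}\prod(t_i-1)$. No worst-case bound independent of $\kappa$ is claimed here.

### 1.3 Method and credits

In logarithmic coordinates, we cut space into polyhedra on which one term of each equation dominates. After division by that term, every monomial is a decaying exponential. Such functions can be tracked with few cells, however steep they are.

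The condition number is a localized version of the one in [TT]. Piecewise low-degree approximation goes back to Yomdin (see [YC]), and Moroz [Mo] used it for univariate root finding. Lemma 4.1 adapts Seidel's proof of the upper bound theorem [Se]. Section 7 uses two nested sets, as in persistent homology [CEH]. Section 8 combines a weak form of Bihan's tropical bound [Bi] with random sampling in the spirit of Clarkson and Shor [CS].

## 2. The condition number

Write $\|\cdot\|$ for the maximum norm and its operator norm, and put $I_R=[-R,R]^n$. For a $q\times n$ matrix $J$, let
$$\sigma(J)=\min_{\|\lambda\|_1=1}\|\lambda^TJ\|_1 .$$
This function is $1$-Lipschitz. For invertible $J$ it equals $1/\|J^{-1}\|$.

We treat the $2^n$ orthants separately by substituting $x_j=\pm2^{y_j}$ and absorbing the signs into the $\xi_{ia}$. Put
$$\ell_{ia}(y)=w_{ia}+\langle a,y\rangle,\qquad p_{ia}=\frac{2^{\ell_{ia}}}{\sum_{b\in A_i}2^{\ell_{ib}}},\qquad G_i=\sum_a\xi_{ia}p_{ia}.$$
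The zeros of $G:\mathbb R^n\to\mathbb R^q$ correspond to the zeros of $f$ in the orthant.

Let $K\ge1$ be the least power of two exceeding all $|\xi_{ia}|$, and let $M=K(nd)^2$. We have $\nabla p_{ia}=(\ln2)\,p_{ia}(a-\sum_bp_{ib}b)$. Differentiating again and using $2\ln^22<1$ gives
$$\|DG\|\le Knd,\qquad DG\text{ is $M$-Lipschitz}.\tag{2.1}$$

**Definition.** Let
$$\delta=\min\Bigl\{1,\ \inf_{y}\max\bigl(\|G(y)\|,\sigma(DG(y))\bigr)\Bigr\},\qquad \kappa=K/\delta,$$
where the infimum runs over all orthants and all $y\in\mathbb R^n$.

For a *label* $m\in\prod_iA_i$, put
$$u_{ia}=\ell_{ia}-\ell_{im_i},\qquad E_{ia}=2^{u_{ia}},\qquad Z_i=\sum_aE_{ia},\qquad H_i=\sum_a\xi_{ia}E_{ia}=Z_iG_i .$$
The polyhedra $P_m=\{y:\text{all }u_{ia}(y)\le0\}$ cover $\mathbb R^n$. On $P_m$ we have $E_{ia}\le1$ and $1\le Z_i\le t$. In particular, $G$ and $DG$ can be evaluated at rational points to any absolute precision in polynomial time.

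The first lemma reduces all of $\mathbb R^n$ to a box.

**Lemma 2.1.** Let $L\ge1$ and $R_L=(nd)^n(L+2d)$. For each $y\in P_m$ there is $y'\in P_m\cap I_{R_L}$ such that, for every $(i,a)$, either $u_{ia}(y')=u_{ia}(y)$ or both values are at most $-L$. Hence every $E_{ia}$ varies by at most $2^{-L}$ on the segment $[y,y']$.

*Proof.* Impose $u_{ia}(y')=u_{ia}(y)$ when $u_{ia}(y)>-L$, and $u_{ia}(y')\le-L$ otherwise. This defines a nonempty polyhedron inside $P_m$. Its constraint matrix has integer entries bounded by $d$, and its right-hand sides are bounded by $L+2d$.

A minimal face is an affine space defined by $k\le n$ independent constraints holding with equality. Choose a nonsingular $k\times k$ submatrix and set the other coordinates to zero. Cramer's rule gives a point of norm at most $n!\,d^n(L+2d)$. ∎

**Proposition 2.2.** For a $\rho$-random square system, put $z_0=\lceil\log(500\rho t^2(nd)^{n+3})\rceil$. Then, for all integers $z\ge z_0$,
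$$\mathbb P(\log\kappa>9nz)\le2^{-z/2}.$$
For $q<n$ the same holds with some $z_0=O_n(\log\rho td)$.

*Proof.* Put $h=2^{-4nz}$, $R=R_{8nz}$ and $B=3t2^z(nd)^2$. Then $RB\le9t(nd)^{n+3}4^z$. By Markov's inequality, $\mathbb P(K>2^z)\le nt2^{-z}$.

Suppose that $K\le2^z$ and $\kappa>2^{9nz}$. In some orthant and some $P_m$, there is a point where $\|G\|$ and $\sigma(DG)$ are both below $h^2$. Since $\nabla H_i=Z_i\nabla G_i+G_i\nabla Z_i$, at this point
$$\|H\|\le th^2,\qquad \sigma(DH)\le t(1+nd)h^2 .$$
Moving the point by Lemma 2.1 changes $H$ and $DH$ by at most $tKnd\,h^2$. So there is $y'\in P_m\cap I_R$ with
$$\|H(y')\|\le Bh^2,\qquad\sigma(DH(y'))\le Bh^2.\tag{2.2}$$

Fix the orthant and $m$. Condition on the coefficients $\xi_{ia}$ with $a\ne m_i$, which we may assume are bounded by $2^z$. Now $H$ is a fixed map plus the random vector $(\xi_{im_i})_i$, whose density is at most $\rho^q$. On the convex set $P_m$, the fixed matrix function $DH$ is bounded by $B$ and is $B$-Lipschitz.

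*The case $q=n$.* Cover $I_R$ by at most $(3R/h)^n$ cubes of side $h$. In each cube $Q$ that meets $\{y\in P_m:\sigma(DH(y))\le Bh^2\}$, fix such a point $y_Q$. Fix also $\lambda$ with $\|\lambda\|_1=1$ and $\|\lambda^TDH(y_Q)\|_1\le Bh^2$.

If (2.2) holds with $y'\in Q$, Taylor's formula gives
$$\|H(y_Q)\|\le2Bh,\qquad|\lambda^TH(y_Q)|\le3Bh^2 .$$
Some $|\lambda_i|$ is at least $1/n$, so this confines $H(y_Q)$ to a set of volume at most $(4Bh)^{n-1}\,6nBh^2$. Summing over cubes, labels and orthants bounds the probability by
$$(48\rho tRB)^nh\le\bigl(432\rho t^2(nd)^{n+3}4^{-z}\bigr)^n\le2^{-z}.$$
Finally, $(nt+1)2^{-z}\le2^{-z/2}$.

*The case $q<n$.* We use the following case of Yomdin's quantitative Sard theorem [YC, Chapter 9]. Let $\Phi$ map the Euclidean unit ball of $\mathbb R^n$ to $\mathbb R^q$, with derivatives of orders $1,\dots,2n$ bounded by $1$. For $0<\epsilon\le1$, consider the points where the $q$th singular value of $D\Phi$ is at most $\epsilon$. Their images can be covered by $O_n(\epsilon^{1/2-q})$ balls of radius $\epsilon$.

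Cover $P_m\cap I_R$ by $O_n((Rd)^n)$ Euclidean balls of radius $1/(nd)$ with centers in $P_m$. On each ball, $u_{ia}\le1$. After rescaling the ball, the theorem applies to the fixed part of $H/B$ with $\epsilon=h^2$. Thus (2.2) in that ball confines $(\xi_{im_i})_i$ to a set of volume $O_n(B^qh)$. The total probability is $O_n((\rho tRdB)^nh)$, and we conclude as before. ∎

## 3. From samples to certified zeros

Put $U_\eta=\{y:\|G(y)\|\le\eta\}$. An *$\eta$-sample* is a finite set of rational points of $U_\eta$ that meets every connected component of $U_\eta$ containing a zero of $G$. In this section $q=n$.

**Lemma 3.1.** Let $\eta=Mr^2$. Suppose $y\in U_\eta$ and $\sigma(DG(y))\ge4Mr$. Then the cube $y+I_{2r}$ contains the component of $U_\eta$ through $y$. It contains exactly one zero $\zeta$, and $\|\zeta-y\|\le r/2$. From rational $y$ and $r$, an output point for this zero can be computed in polynomial time.

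*Proof.* By (2.1), the map $v\mapsto v-DG(y)^{-1}G(v)$ is a $\frac12$-contraction on the cube. It moves $y$ by at most $r/4$. This gives $\zeta$, and iterating with rounding computes $\zeta$ to any precision in polynomial time. On the boundary of the cube,
$$\|G\|\ge(4Mr-2Mr)\,2r-Mr^2>\eta ,$$
so the component stays inside.

It remains to obtain Smale's inequality. Let $x^*$ be the zero of $f$ corresponding to $\zeta$, and write $x_j=x^*_j(1+z_j)$. Newton's method for $f$ becomes Newton's method for
$$F_i(z)=\sum_a\xi_{ia}p_{ia}(\zeta)(1+z)^a .$$
Here $DF(0)=DG(\zeta)/\ln2$, so $\sigma(DF(0))\ge2Mr$. The hypothesis and (2.1) give $r\le1/(4nd)$. Hence $DF$ is $3M$-Lipschitz on $I_{r/3}$, and $\sigma(DF)\ge Mr$ there. A Newton step from $z\in I_{r/3}$ therefore gives a point of norm at most $\frac3{2r}\|z\|^2$.

Output a point with all $z_j\in[r/12,r/6]$. For $k\ge1$, its iterates satisfy
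$$\|z^{(k)}\|\le4^{1-2^k}\,r/6\le2^{1-2^k}\min_j|z_j^{(0)}|. \qquad ∎$$

**The solver.** In each orthant, run the following stage for $k=1,2,\dots$, with $r=2^{-k}$.

1. Compute an $Mr^2$-sample.
2. At each sample point $y$, compute a rational matrix $J$ within $Mr$ of $DG(y)$. Test whether $\sigma(J)\ge5Mr$.
3. If all points pass, remove duplicates, output one point per zero by Lemma 3.1, and stop.

If the solver stops, it has found every zero, by Lemma 3.1 and the definition of a sample.

Sample points with the same zero are at distance at most $r$. Points with different zeros are at distance more than $3r/2$. To remove duplicates, keep one point in each cube of a grid of side $r$ and compare points in adjacent cubes. With sorting, this costs $3^n$ times a polynomial per point.

If $6Mr\le\delta$, every sample point has $\|G\|<\delta$. It therefore has $\sigma(DG)\ge6Mr$ and passes the test. So the solver stops by stage
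$$k=\lceil\log(6(nd)^2\kappa)\rceil.\tag{3.1}$$

The next two sections give two ways to perform step 1.

## 4. A sampler for every input

Here $q\le n$ is arbitrary.

**Lemma 4.1.** Given an integer $R\ge1$, one can compute at most $(2n)^{Cn}t^n$ rational $n$-simplices that cover $I_R$ and lie in $I_{R+2}$. Each has a label $m$ such that all $u_{ia}\le1$ on it. The cost is $(2n)^{Cn}t^n$ times a polynomial in $t$ and $\log dR$.

*Proof.* Take the $q$ families of affine functions $\{\ell_{ia}\}_a$. Add the $n$ families $\{0,\ y_j-R-1,\ -y_j-R-1\}$. There are $T\le n(t+3)$ functions in all. Put $\Gamma=2(n+1)!\,d^n$ and $\epsilon=1/(2\Gamma)$, and add $\epsilon^k$ to the $k$th function. For integers $\gamma_k$, not all zero,
$$\sum_k|\gamma_k|\le\Gamma\quad\Longrightarrow\quad0<\Bigl|\sum_{k\ge1}\gamma_k\epsilon^k\Bigr|<1.\tag{4.1}$$

*General position.* At a point $y$, let $\mathcal B_i$ be the set of maximizers in family $i$. Subtract one member of each $\mathcal B_i$ from the other members. The gradients of all these differences are linearly independent. Otherwise a minimal dependence would involve at most $n+1$ of them, with integer coefficients bounded by $n!\,d^n$. The corresponding combination of functions would be constant and would vanish at $y$. A sum as in (4.1) would then be an integer, which is impossible.

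Choose one function from each family, taking the constant one in each added family. Call the set where the chosen functions are maximal a *cell*. The nonempty cells are simple $n$-polytopes, and they tile a box between $I_R$ and $I_{R+2}$. Each cell has a label $m$ with all $u_{ia}\le1$ on it. The vertices are the points of this box where $\sum_i(|\mathcal B_i|-1)=n$.

*Finding the vertices.* Fix a vertex $v$ and consider only the families with $|\mathcal B_i|\ge2$. They contain at most $2n$ maximizers in total. Write $g=(\epsilon,\dots,\epsilon^n)$ as
$$g=\sum_i\sum_{\ell\in\mathcal B_i}\lambda_\ell\nabla\ell,\qquad\sum_{\ell\in\mathcal B_i}\lambda_\ell=0\ \text{ for each }i.$$
By (4.1), $g$ is not in the span of $n-1$ gradient differences, so no $\lambda_\ell$ vanishes. After replacing $g$ by $-g$ if necessary, at most $n$ of the $\lambda_\ell$ are positive.

Consider the polyhedron on which each function with $\lambda_\ell>0$ is maximal in its family. Let $\mu_i$ denote the maximum of family $i$. On this polyhedron,
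$$\langle g,y-v\rangle=\sum_i\ \sum_{\ell\in\mathcal B_i,\ \lambda_\ell<0}|\lambda_\ell|\,\bigl(\mu_i(y)-\ell(y)\bigr)\ge0,\tag{4.2}$$
with equality only at $v$. Thus every vertex is the unique optimum of a linear program specified by a sign and at most $n$ functions. There are at most $2\sum_{k\le n}\binom Tk\le2(e(t+3))^n$ such programs, and we solve them all.

*Simplices.* A vertex lies in $\prod|\mathcal B_i|\le2^n$ cells. In each, it starts $n!$ flags of faces $F_0\subset\dots\subset F_n$. Let $v_F$ be the lexicographically least point of $F$, found by linear programming.

The simplices $\operatorname{conv}(v_{F_0},\dots,v_{F_n})$ cover the cell. This follows by induction on dimension, because a ray from $v_F$ through another point of $F$ leaves $F$ through a facet. Degenerate simplices may be discarded. ∎

**Lemma 4.2.** Given also an integer $L\ge1$, each simplex can be cut into at most $(C\log ndR)^{n+1}$ polytopes, called *pieces*, with $O(n)$ facets each. On every piece, each $E_{ia}$ is within $2^{-L}$ of a rational polynomial $\tilde E_{ia}$ of degree $O(n(L+\log n))$. All coefficients have polynomial bit size, and the total cost is $t^{n+C}(n(L+\log dR))^{Cn}$.

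*Proof.* Let the simplex have vertices $v_0,\dots,v_n$ and barycentric coordinates $\lambda_0,\dots,\lambda_n$. Then
$$E_{ia}=2\prod_{k=0}^ne^{-\beta_k\lambda_k},\qquad\beta_k=(1-u_{ia}(v_k))\ln2\in[0,2^b],$$
where $b=O(\log ndR)$ is an integer independent of $(i,a)$. Cut the range of each $\lambda_k$ into $[0,2^{-b}]$ and the $b$ dyadic intervals $[h/2,h]$ above it.

On an interval with right endpoint $h$, expand
$$e^{-\beta\lambda}=\sum_{j\ge0}e^{-\beta h}\frac{(\beta h)^j}{j!}\Bigl(1-\frac\lambda h\Bigr)^j .$$
The coefficients are nonnegative and sum to $1$. On $[h/2,h]$, truncation at degree $N$ therefore has error at most $2^{-N}$, *whatever the value of $\beta$*. On the first interval $\beta h\le1$, and the error is at most $1/(N+1)!\le2^{-N}$.

The truncations take values in $[0,1]$, so multiplying them approximates $E_{ia}$ within $2(n+1)2^{-N}$. Take $N=L+O(\log 2n)$ and round the coefficients of the truncations to $O(N)$ bits. ∎

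Given $\eta>0$, we obtain on each piece rational polynomials $\tilde H_i$ within $\eta/8$ of $H_i$. Let $X(\eta,R)$ be the union of the sets
$$\{y\in\text{piece}:\ |\tilde H_i(y)|\le\eta/4\text{ for all }i\}.\tag{4.3}$$
Since $1\le Z_i\le2t$ on a piece,
$$U_{\eta/16t}\cap I_R\ \subset\ X(\eta,R)\ \subset\ U_{\eta/2}\cap I_{R+2}.\tag{4.4}$$

We use a standard result [BPR, Chapter 13]. Let a subset of $\mathbb R^n$ be defined by $s$ inequalities of degree at most $N\ge2$ and bit size $\tau$. One can compute at most $(sN)^{O(n)}$ points of it, meeting every connected component, and approximate them to $b$ bits, at cost $(sN)^{O(n)}(\tau+b)^{O(1)}$.

**Sampler A.** Take the least integer $L\ge1$ with $tK2^{-L}\le\eta/16t$, and let $R=R_L$. Compute points meeting every component of every set (4.3). Round them to within $\eta/2M$.

This is an $\eta$-sample. By Lemma 2.1, every zero is joined to a point of $I_R$ by a segment in $U_{\eta/16t}$. By (4.4), that point is joined to a computed point within $U_{\eta/2}$. By (2.1), the segment to the rounded point stays in $U_\eta$.

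**Proof of Theorem 2.** With Sampler A, stage $k$ costs at most $t^{n+C}(n(k+\log tdK))^{Cn}$. Summing over the orthants and the stages allowed by (3.1) gives the first bound, since $K\le\kappa$.

Proposition 2.2 gives $(\mathbb E\log^j\kappa)^{1/j}=O(n(z_0+j))$ for all $j\ge1$. Taking $j=Cnk$ gives the moment bound. The final algorithm interleaves this solver with another, which at most doubles the cost. ∎

## 5. A sampler for random inputs

We now remove $n$ and $\log d$ from the base of the exponential. Let $q=n$.

On a full-dimensional $P_m$, put $s_{ia}=1/(1-u_{ia})\in(0,1]$. A *cell of level $j$* is a full-dimensional subset of $P_m$ obtained by confining each $s_{ia}$, $a\ne m_i$, to a closed dyadic interval of length $2^{-j}$. These conditions are linear in $y$, so cells are polyhedra.

Inside one $P_m$, the cells are cut out by at most $nt2^j$ hyperplanes. Hence the total number of cells of level $j$ is at most
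$$t^n\sum_{k\le n}\binom{nt2^j}{k}\le(et^22^j)^n.\tag{5.1}$$
The function $s\mapsto2^{1-1/s}$ has derivative at most $8/(e^2\ln2)<2$. So each $E_{ia}$ varies by at most $2^{1-j}$ on a cell.

For each cell $P$, linear programming gives a rational point $y_P\in P$ of polynomial bit size. Neither the cells nor these points depend on $\xi$.

**Sampler B.** Start with the cells of level $0$. To examine a cell $P$ of level $j$, compute the numbers
$$|H_i(y_P)|-2^{1-j}\sum_{a\ne m_i}|\xi_{ia}|\qquad(i=1,\dots,n)$$
to within $2^{-j}$. Discard $P$ if some computed value exceeds $2^{-j}$. Otherwise retain it and examine its subcells of level $j+1$. In stage $k$, stop at level $j=2k+\lceil\log t\rceil$ and return the points of the cells retained at that level.

A discarded cell contains no zero. A retained cell satisfies
$$|H_i(y_P)|\le2^{1-j}\Bigl(1+\sum_{a\ne m_i}|\xi_{ia}|\Bigr)\quad\text{for all }i.\tag{5.2}$$
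Thus $\|G\|\le\|H\|\le4tK2^{-j}$ throughout it. At the last level this is at most $Mr^2$. Since cells are convex, the output is an $Mr^2$-sample.

To list subcells, bisect the intervals one at a time and drop the parts with empty interior. This takes at most $2nt$ linear programs per subcell.

**Proof of Theorem 1.** Interleave the two solvers given by Samplers A and B, and stop when either finishes.

The coefficient $\xi_{im_i}$ enters $H_i(y_P)$ with multiplier $1$ and does not occur on the right of (5.2). Condition on the other coefficients and use the independence of the equations. This shows that (5.2) has probability at most $(4\rho t2^{-j})^n$.

A cell of positive level is examined only if its parent is retained. By (5.1), the expected number of cells examined at any level is at most
$$(et^22^j)^n\,(8\rho t2^{-j})^n=(8e\rho t^3)^n .$$

Let $z=C'nz_0$ for a large absolute integer $C'$, and let $\mathcal E$ be the event $\log\kappa\le9nz$. On $\mathcal E$, solver B needs $O(nz)$ stages per orthant, each with $O(nz)$ levels. Each examined cell costs at most $3^n(ntz)^C$, including the work of Section 3. Therefore
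$$\mathbb E[\mathrm{cost}_B\,\mathbf 1_{\mathcal E}]\le6^n(8e\rho t^3)^n(ntz)^C .$$

Outside $\mathcal E$ we use solver A. By the Cauchy–Schwarz inequality, Theorem 2 and Proposition 2.2,
$$\mathbb E[\mathrm{cost}_A\,\mathbf 1_{\mathcal E^c}]\le t^{n+C}(2z_0^2)^{Cn}\,2^{-z/4}\le t^{n+C}$$
when $C'$ is large enough. Since $z=O(n^2\log(n\rho td))$, the theorem follows. ∎

**Remark 5.1 (vanishing coordinates).** Suppose exactly $q'$ of the $f_i$ are not identically zero on a coordinate subspace of dimension $k$. Apply Proposition 2.2 to the restricted system, adding $q'-k$ dummy variables if $q'>k$. Almost surely, its zeros in the torus of that subspace form a possibly empty manifold of dimension $k-q'$, and there are none if $q'>k$. Running the algorithm on the subspaces with $q'\ge k$ therefore finds every isolated real zero, as an approximate zero of the restricted system. The cost grows by a factor at most $2^n$.

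## 6. Lower bounds: proof of Theorem 3

Take a variable $s$ with the equation $\xi+\xi's=0$, and put $B=100nt$. The event $|s|\le\frac12$ has probability $\frac2\pi\arctan\frac12>0.29$. Except with probability $0.02$, all the at most $nt$ coefficients used below have modulus in $[1/B,B]$. Assume both events.

Fix $0<\theta\le\frac12$. Let $Q$ be the least even integer with $2^{Q\theta}>2tB^2$, and put $\tau=|s|^{-Q}\ge2^Q$. For a set $S=\{\alpha_1<\dots<\alpha_l\}$ of $l<t$ nonnegative integers, consider
$$g_S(x)=\sum_{j=0}^l\xi_j\,s^{Q(\alpha_1+\dots+\alpha_j)}x^j .$$
At $|x|=\tau^v$, the $j$th term has modulus $|\xi_j|\tau^{(v-\alpha_1)+\dots+(v-\alpha_j)}$.

If $v$ is at distance at least $\theta$ from $S$, one term exceeds the sum of the others, so $g_S(x)\neq0$. As $v$ goes from $\alpha_j-\theta$ to $\alpha_j+\theta$, the dominant degree goes from $j-1$ to $j$. Hence $g_S(x)g_S(-x)$ changes sign. So for each $j$ there is a real zero with $|v-\alpha_j|<\theta$.

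(a) Use $n-1$ such equations in separate variables, with $S=\{1,\dots,t-1\}$ and $\theta=\frac12$. With probability at least $\frac14$ there are at least $(t-1)^{n-1}$ real zeros.

(b) Suppose we are given sets $S_1,\dots,S_k$ and a target $\alpha\ge1$. We encode the question whether $\alpha\in S_1+\dots+S_k$. Take $\theta=1/(4k)$ and the equations $g_{S_i}(x_i)=0$. At a solution, $X=x_1\cdots x_k$ has $|X|=\tau^v$ with $v$ within $\frac14$ of an element of $S_1+\dots+S_k$. Every element occurs in this way.

Add two equations of the form $\xi_0V+\xi_1Wz+\xi_2Vz^2=0$, each with its own new variable $z$, where
$$(V,W)=(1,\ Xs^{Q(\alpha-1/2)})\quad\text{and}\quad(V,W)=(Xs^{Q(\alpha+1/2)},\ 1).$$
Assume also that $\xi_0\xi_2>0$ in both. Such an equation has a real zero, necessarily nonzero, if $|W/V|\ge\tau^{1/4}$. It has none if $|W/V|\le\tau^{-1/4}$. Hence the whole system, with $n=k+3$, has a zero in $(\mathbb R^*)^n$ exactly when $\alpha\in S_1+\dots+S_k$.

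The assumed events have joint probability more than $0.29/4-0.02>\frac1{20}$. Conditioning on them multiplies the expected running time by at most $20$. We can generate the conditioned digits by rejection sampling, with negligible statistical error. Markov's inequality then turns the supposed algorithm into a bounded-error algorithm for the encoded question. With $S_i=\{0,\alpha_i\}$, this question is Subset Sum, and $t=3$.

(c) Split a Subset Sum instance with $N$ items of polynomial bit length into $k$ groups. Let $S_i$ consist of the subset sums of group $i$, so that $t\le2^{\lceil N/k\rceil}+1$. For fixed $k$, the reduction takes time $2^{O(N(1+\nu(k+3))/k)}N^{O_k(1)}$. Taking $k$ large gives time $O(2^{\epsilon N})$ for every $\epsilon>0$. By the sparsification lemma [IPZ] and the usual reduction from 3-SAT, the randomized Exponential Time Hypothesis fails. ∎

## 7. Homology: proof of Theorem 4

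Constants may now depend on $n$. In a fixed number of variables, first-order decision and compatible triangulation of compact semialgebraic sets take polynomial time [BPR, Chapters 5 and 11].

**Step 1: estimating $\delta$.** The entries of $G$ and $DG$ are explicit rational functions of the $E_{ia}$, whose denominators are powers of $Z_i\ge1$. In the definition of $\delta$, replace $\mathbb R^n$ by the pieces for $R=R_L$, replace $E_{ia}$ by $\tilde E_{ia}$, and truncate $\xi$ to precision $2^{-L}$. By Lemmas 2.1 and 4.2, the value changes by at most $(tdK)^{O(1)}2^{-L}$.

The new value can be approximated in polynomial time by the decision procedure. Increasing $L$ until the error is a small fraction of the value yields $\delta'\in[\delta/2,\delta]$. This happens at $L=O(\log td\kappa)$.

**Step 2: retracting.** Fix an orthant and let $V=G^{-1}(0)$. For $\eta<\delta$ we have $\sigma(DG)\ge\delta$ on $U_\eta$. The vector field $-DG^T(DG\,DG^T)^{-1}G$ has norm $O(\|G\|/\delta)$ there. Its flow multiplies $G$ by $e^{-s}$ in time $s$. The flow therefore converges uniformly, and $V$ is a deformation retract of $U_\eta$.

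**Step 3: moving continuously into a box.** Given $0<\gamma<1$, we construct a continuous map $\phi:\mathbb R^n\to I_R$ such that
$$\|G(z)-G(y)\|\le\gamma\quad\text{for all }z\in[y,\phi(y)].$$
Consider the relative entropy
$$\mathcal D(y,z)=\sum_{i,a}p_{ia}(y)\ln\frac{p_{ia}(y)}{p_{ia}(z)} .$$
It is continuous, convex in $z$, and zero at $z=y$. Pinsker's inequality gives $\|G(z)-G(y)\|\le K\sqrt{2\mathcal D(y,z)}$.

For the point $y'$ of Lemma 2.1,
$$\ln\frac{p_{ia}(y)}{p_{ia}(y')}=\bigl(u_{ia}(y)-u_{ia}(y')\bigr)\ln2+\ln\frac{Z_i(y')}{Z_i(y)} .$$
The first summand is at most $2d+ndR_L$, and it vanishes unless $p_{ia}(y)\le2^{-L}$. The second is at most $t2^{-L}$. Hence
$$\mathcal D(y,y')\le nt2^{-L}(1+2d+ndR_L)<\gamma^2/2K^2$$
for some $L=O(\log(tdK/\gamma))$. Put $R=R_L$.

The strict bound persists, with the same $y'$, on a neighborhood of $y$. Average these points $y'$ with a partition of unity to obtain $\phi$. Convexity gives the bound on each whole segment. The algorithm needs only $R$, not $\phi$.

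**Step 4: two nested sets.** Put $\eta=\delta'/16t$ and $\gamma=\eta/16t$. Let $X_1=X(\eta,R)$ and $X_2=X(\delta',R+2)$. By (4.4),
$$\phi(V)\subset X_1\subset U_{\eta/2},\qquad\phi(U_{\eta/2})\subset X_2\subset U_{\delta/2},$$
and $[y,\phi(y)]\subset X_2$ for all $y\in X_1$.

The map $\phi:V\to U_{\delta/2}$ is homotopic to the inclusion. By Step 2, $\phi_*:H_*(V)\to H_*(X_2)$ is therefore injective.

The inclusion $X_1\subset X_2$ is homotopic to $\phi|_{X_1}$. Its image in homology is thus contained in $\phi_*H_*(U_{\eta/2})=\phi_*H_*(V)$. It also contains $\phi_*H_*(V)$, because $\phi(V)\subset X_1$. Hence
$$H_*(V;\mathbb Z)\cong\operatorname{im}\bigl(H_*(X_1;\mathbb Z)\to H_*(X_2;\mathbb Z)\bigr).$$
Both sets have descriptions of size polynomial in $t$, $\log d$ and $\log\kappa$. Triangulate the pair and compute the image by integer linear algebra. Proposition 2.2 gives the expected time. ∎

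## 8. The number of zeros: proof of Theorem 5

We bound the density of Gaussian zeros by an average of densities of tropical zeros. Put
$$\psi(s)=\tfrac15\min(e^{-s},e^{s/4}),\qquad\Psi(s)=\int_s^\infty\psi\ \le\ \min(1,e^{-s}).$$
The function $\psi$ is a probability density. For real numbers $(\ell_a)_{a\in A}$ and $a\ne b$, define
$$\mu_{ab}=\int_0^1\!\!\int_{\mathbb R}\theta^{1/4}\,\psi(s-\ell_a)\,\psi(s-\ell_b)\prod_{c\ne a,b}\bigl(1-\theta\Psi(s-\ell_c)\bigr)\,ds\,d\theta .$$
Let $\operatorname{sd}(v)$ be the standard deviation of $v\in\mathbb R^A$ under the probabilities $p_a=e^{\ell_a}/\sum_be^{\ell_b}$.

**Lemma 8.1.** $\operatorname{sd}(v)\le C\sum_{\{a,b\}}\mu_{ab}\,|v_a-v_b|$.

*Proof.* The left side is a seminorm that vanishes on constants. The right side is the integral of its values on the indicator functions of the sets $\{a:v_a>r\}$. So it suffices to treat $v=\mathbf 1_S$. Passing to the complement, we may assume $0<\epsilon:=p(S)\le\frac12$. We must show that
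$$\sum_{a\in S,\ b\notin S}\mu_{ab}\ge\sqrt\epsilon/C .$$

A common shift of the $\ell_a$ changes nothing, so take $\ell_a=\ln p_a$. Consider $s$ with $x=e^s\in[\epsilon,2\epsilon]$. Put $N=\sum_{b\notin S}\min(1,p_b/x)$, so that $\frac12\le N\le1/x$. Since $x\le1$, the definition of $\psi$ gives
$$\sum_{a\in S}\psi(s-\ell_a)=\frac{\epsilon}{5x}\ge\frac1{10},\qquad\sum_{b\notin S}\psi(s-\ell_b)\ge\frac{x^{1/4}N}5,\qquad\sum_c\Psi(s-\ell_c)\le1+N\le3N .$$
For $\theta\le1/(6N)$, the product in $\mu_{ab}$ is therefore at least $\frac12$. Summing over $a,b$ and integrating over these $\theta$ gives at least a constant times
$$x^{1/4}N\cdot N^{-5/4}\ge x^{1/2}\ge\sqrt\epsilon .$$
The range of $s$ has length $\ln2$, which completes the proof. ∎

**The Gaussian side.** Substitute $x=e^{y/2}$. In this section, let $\ell_{ia}(y)$ be $\langle a,y\rangle$ plus the natural logarithm of the variance of the corresponding coefficient. These functions define $p_{ia}(y)$ and $\mu^i_{ab}(y)$ as above.

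Normalized to variance one, $f_i$ becomes $\sum_ag_{ia}\sqrt{p_{ia}}$ with standard Gaussian $g_{ia}$. Its gradient is
$$W_i=\tfrac12\sum_ag_{ia}\sqrt{p_{ia}}\Bigl(a-\sum_bp_{ib}b\Bigr),$$
which is independent of its value. Almost surely all zeros are nondegenerate, by Proposition 2.2. The Kac–Rice formula [ETT, Theorem 2.1] gives
$$\mathbb E\,\#\{\text{positive zeros}\}=(2\pi)^{-n/2}\int_{\mathbb R^n}\mathbb E\,|\det(W_1,\dots,W_n)|\,dy .$$

By Lemma 8.1, for every vector $v$,
$$\mathbb E|\langle W_i,v\rangle|\le C\sum_{\{a,b\}}\mu^i_{ab}\,|\langle a-b,v\rangle| .$$
The $W_i$ are independent, and the determinant is linear in each. Applying this inequality to one vector at a time gives $\mathbb E\,\#\le C^n\Sigma$, where
$$\Sigma=\sum_{\{a_1,b_1\},\dots,\{a_n,b_n\}}|\det(a_i-b_i)_i|\int_{\mathbb R^n}\prod_i\mu^i_{a_ib_i}(y)\,dy .$$

**The tropical side.** Fix $\theta_1,\dots,\theta_n\in(0,1]$. Keep each $a\in A_i$ independently with probability $\theta_i$, obtaining a set $A_i'$. Add to each $\ell_{ia}$ an independent constant $\omega_{ia}$ with density $\psi$. Call $y$ a *crossing* if each family $A_i'$ has exactly two maximizers $a_i,b_i$ at $y$, and the vectors $a_i-b_i$ are independent.

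There are at most $\prod|A_i'|$ crossings. Bihan [Bi] proves a sharper bound, but this one follows as in (4.2). Fix a generic vector $g$ and order each pair so that $g=\sum\lambda_i(a_i-b_i)$ with all $\lambda_i>0$. The crossing is then the unique minimizer of $\langle g,\cdot\rangle$ on the region where all the $a_i$ are maximizers. So it is determined by $(a_1,\dots,a_n)$.

Now fix pairs with independent differences. The equations
$$\ell_{ia_i}(y)+\omega_{ia_i}=\ell_{ib_i}(y)+\omega_{ib_i}=s_i\qquad(i=1,\dots,n)$$
express these $2n$ constants as an affine function of $(y,s)$, with Jacobian $|\det(a_i-b_i)_i|$. The probability that the pairs form a crossing is therefore
$$|\det(a_i-b_i)_i|\int_{\mathbb R^n}\prod_i\Bigl[\theta_i^2\int_{\mathbb R}\psi(s-\ell_{ia_i})\,\psi(s-\ell_{ib_i})\prod_{c\ne a_i,b_i}\bigl(1-\theta_i\Psi(s-\ell_{ic})\bigr)\,ds\Bigr]dy .$$
The sum of these probabilities is at most $\mathbb E\prod|A_i'|=\prod\theta_it_i$. Multiplying by $\prod\theta_i^{-7/4}$ and integrating over $(0,1]^n$ gives
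$$\Sigma\le\prod_it_i\int_0^1\theta^{-3/4}\,d\theta=4^n\prod_it_i .$$
If some $t_i=1$, there are no positive zeros. Otherwise $t_i\le2(t_i-1)$, and the theorem follows. ∎
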